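\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\ep}{\varepsilon}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\todd}{\tau_{\rm odd}}
\newcommand{\tev}{\tau_{\rm ev}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\blacksquare$\medskip}

\begin{document}
\title[Quantum super Ptolemy transformations]{Quantum Super Ptolemy Transformations and\\ Three-Dimensional Supergravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We quantize the super Ptolemy transformation of decorated super-Teichm\"uller space as a unitary operator. Combined with the convex hull construction, it yields a topological invariant $Z_b(M,\sigma)$ of every cusped hyperbolic three-manifold $M$ with spin structure $\sigma$. The invariant is a state integral with real variables on edges and odd variables on faces. We prove its volume conjecture for all $M$, with no assumption that a geometric triangulation exists. The leading coefficient is the ratio of odd to even torsion expected in three-dimensional supergravity. Along the way we prove the conjecture of Garoufalidis and Yoon that the determinant of the odd Ptolemy equations is the $\C^2$-torsion polynomial.
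\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Let $M$ be a connected oriented hyperbolic three-manifold, complete and of finite volume, with $s\geq1$ cusps. A spin structure $\sigma$ on $M$ amounts to a lift $\rho:\pi_1(M)\to SL(2,\C)$ of the holonomy. It therefore gives a representation in the complex supergroup $OSp(1|2)$, whose Lie superalgebra is $sl_2\oplus\C^2$. Each summand carries a torsion.

The {\it odd torsion} $\todd(M,\sigma)$ is the Reidemeister torsion with coefficients in $\C^2$. It is normalized as the value at $t=1$ of the torsion polynomial of \cite{DFJ}, and is zero if the coefficients are not acyclic. The {\it even torsion} $\tev(M)$ is the 1-loop invariant of Dimofte and Garoufalidis \cite{DG}, recalled in \eqref{tev} below, which Ming and Wu \cite{MW} have identified with the adjoint torsion. It depends on a choice of meridian $\mathfrak m_j$ on each cusp. Completing $\mathfrak m_j$ to a basis $\mathfrak m_j,\mathfrak l_j$ determines the cusp modulus $\kappa_j$, with $\im\kappa_j>0$.

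In two dimensions, Penner and Zeitlin \cite{PZ} gave coordinates on the decorated super-Teichm\"uller space of a triangulated surface: a $\lambda$-length on each edge and an odd $\mu$-invariant on each triangle. The spin structure is recorded by an orientation of the dual fatgraph. Suppose that an edge $e$ is flipped to $e'$, and let $m_1,m_2$ be the products of the $\lambda$-lengths on opposite sides of the quadrilateral. Their {\it super Ptolemy transformation} reads
$$\lambda_e\lambda_{e'}=m_1+m_2+\sqrt{m_1m_2}\,\theta\theta',$$
while the two $\mu$-invariants $\theta,\theta'$ are rotated through the angle $\arctan\sqrt{m_1/m_2}$. They suggested that this theory should be quantized and should govern $(2+1)$-dimensional supergravity. The suggestion has since been pursued in several ways:

\medskip
\noindent$\bullet$ Aghaei, Pawelkiewicz and Teschner \cite{APT} constructed a projective quantization of one chirality of the surface theory. Aghaei, Pawelkiewicz and Yamazaki \cite{APY} proposed a spin TQFT extending it and computed partition functions for a class of examples.

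\medskip
\noindent$\bullet$ Garoufalidis and Yoon \cite{GY} wrote super Ptolemy equations for ideal tetrahedra and conjectured that the determinant of the odd equations is the torsion polynomial. This was proved for fibered manifolds in \cite{DGY}.

\medskip
\noindent$\bullet$ In physics, three-dimensional supergravity has been studied through superconformal blocks; see \cite{Eb}.

\medskip
What has been missing is a partition function that is defined and topologically invariant for a general hyperbolic spin manifold, together with a proof that it has the right classical limit. We supply both for cusped manifolds. Fix $b>0$, so that $b^2$ plays the role of Planck's constant. Our first result concerns surfaces.

\medskip
\noindent{\bf Theorem A.} {\it To each flip of an ideal triangulation with oriented dual fatgraph there is associated a unitary operator on square integrable functions of one real variable per edge and one odd variable per triangle. These operators satisfy the involution, commutation and pentagon relations with no projective phase. After its kernel is multiplied by a plane wave determined by given $\lambda$-lengths, the operator of a flip converges as $b\to0$ to the linearization of the super Ptolemy transformation at those $\lambda$-lengths.}

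\medskip
The kernel of this operator is the weight of a flat ideal tetrahedron. Weights of general tetrahedra then define a state integral, and our main result is the following.

\medskip
\noindent{\bf Omnibus Theorem B.} {\it Let $(M,\sigma)$ be any cusped hyperbolic spin three-manifold. The state integral on a triangulation subordinate to the canonical convex hull decomposition of $M$ defines a real number $Z_b(M,\sigma)$. It is independent of all choices and is a topological invariant of $(M,\sigma)$. Moreover,
$$\lim_{b\to0}\;e^{\Vol(M)/2\pi b^2}\,Z_b(M,\sigma)=\frac{|\todd(M,\sigma)|}{|\tev(M)|\,\prod_{j=1}^s\sqrt{2\im\kappa_j}}.$$
In particular, $2\pi b^2\log Z_b(M,\sigma)\to-\Vol(M)$ whenever $\todd(M,\sigma)\neq0$.}

\medskip
When $s=1$, and so for every hyperbolic knot, the odd torsion is non-zero for all spin structures \cite{MFP}. The formula has the form predicted by $OSp(1|2)$ Chern--Simons theory with both chiralities: the action is the volume, the gravitino determinant is in the numerator, and the graviton determinant is in the denominator. The numerator is identified by means of

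\medskip
\noindent{\bf Theorem C.} {\it The conjecture of Garoufalidis and Yoon holds. On every ideal triangulation, the normalized determinant of the odd Ptolemy equations equals the $\C^2$-torsion polynomial up to a factor $\pm t^n$.}

\medskip
The scope of Theorem B has three limits. We do not derive $Z_b$ from a path integral, and we do not treat closed manifolds. We also do not prove that an arbitrary triangulation with an angle structure computes $Z_b$, although the state integral is unchanged by 3--2 moves.

We close with the sources of the ingredients. The bosonic model is that of Kashaev, Luo and Vartanov \cite{KLV}, a Turaev--Viro version of \cite{AK}, whose asymptotics have been studied by Wong \cite{Wong}. The scalar integral behind our pentagon is the supersymmetric star-triangle relation of \cite{HPS}; we include a proof because its signs are essential here. The same special functions occur in complex Chern--Simons theory at level two \cite{Dim}, and torsion appears in a related way in \cite{McP}. Odd variables on faces are used in \cite{GK,KS}, and subdivisions of the canonical decomposition are used to define an invariant in \cite{GHRS}. The proof of Theorem C is an odd counterpart of the comparison of complexes in \cite{MW}.

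\section*{Bosonic background and beyond}

A {\it triangulation} $\T$ is a finite collection of oriented tetrahedra with some or all faces glued in pairs, reversing orientation. The faces of the tetrahedra before gluing are called {\it sides}. A {\it quad} is a pair of opposite edges of a tetrahedron, and the three quads $q,q',q''$ are ordered counterclockwise as seen from any vertex.

A {\it state} assigns a real number $x_e$ to each edge. Let $x_q$ be the sum over the two edges in $q$, and define the {\it shear} $y_q=x_{q'}-x_{q''}$. We use two elementary facts.

\smallskip
\noindent(a) The shear at an edge is a sum of one term from each adjacent side, namely the difference of $x$ on the other two edges of that side. Terms from glued sides cancel. Hence the sum of the shears in a fan of tetrahedra about an edge depends only on the first and last sides, and it vanishes about an interior edge.

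\smallskip
\noindent(b) All shears vanish exactly when $x_{ij}=u_i+u_j$ for a function $u$ on the vertices. Indeed, this is clear in one tetrahedron, and $u_i=(x_{ij}+x_{ik}-x_{jk})/2$ is determined by any face at $i$. We call such a state a {\it gauge transformation}.

\smallskip
Each tetrahedron also carries {\it angles} $\alpha_q$ with sum $\pi$. It is {\it positive} if all $\alpha_q>0$ and {\it flat} if its angles are $0,0,\pi$. No condition is imposed about the edges unless stated. With $Q=b+b^{-1}$, we put
$$z_q=Q\alpha_q/\pi+iy_q,\qquad\text{so that}\qquad z_q+z_{q'}+z_{q''}=Q.$$
The weight of a positive tetrahedron in \cite{KLV} is $\prod_qS_b(z_q)$, where $S_b$ is the double sine function. We shall need the following classical results.

\medskip
\noindent{\bf Omnibus Theorem D.} {\it {\rm(i)} \cite{NZ} Let $\T$ be an ideal triangulation of $M$ with $N$ tetrahedra. Give $Y=\bigoplus_\Delta\R^3/\R(1,1,1)$ the form $\Omega(w,w')=\sum_{\Delta,q}w_q(w'_{q'}-w'_{q''})$. Each edge and each peripheral curve defines a vector in $Y$, the coefficients of its gluing equation. The edge vectors span a space of dimension $N-s$, which is $\Omega$-orthogonal to itself and to the peripheral vectors. On peripheral vectors, $\Omega$ is twice the intersection form up to sign. To first order at the complete structure, the logarithmic holonomy of $\mathfrak l_j$ is $\kappa_j$ times that of $\mathfrak m_j$.

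{\rm(ii)} \cite{EP} The convex hull construction with cusp cross-sections of equal area decomposes $M$ canonically into convex ideal polyhedra, called cells.

{\rm(iii)} \cite[Chapter 7]{GKZ} Any two regular triangulations of a convex polytope are related by bistellar flips.}

\medskip
We regard the cells as Euclidean polytopes in the Klein model. A triangulation {\it subordinate} to the canonical decomposition is obtained by choosing a regular triangulation of each cell. On each face one then connects the two induced triangulations by a sequence of flips, inserted as flat tetrahedra. With its hyperbolic angles, such a triangulation has total angle $2\pi$ about every edge.

Two new difficulties arise. First, the super weight has eight components, and these must be glued with signs supplied by the spin structure. Second, the weight of a flat tetrahedron has poles on the contour of integration, and the saddle point lies on them. We overcome this by treating flat tetrahedra as operators on Schwartz space, whose Fourier multipliers are regular.

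\section{Kasteleyn orientations and the tetrahedral weight}

Form a graph whose vertices are the sides of $\T$. Join two sides if they belong to the same tetrahedron, and also if they are glued together. An orientation of this graph is written $\ep_{fg}=-\ep_{gf}=\pm1$, and the {\it sign} of a path is the product of the $\ep_{fg}$ along it. Following \cite{CR,PZ}, we call $\ep$ {\it Kasteleyn} if

\smallskip
\noindent(K1) the three sides at a vertex of a tetrahedron, taken counterclockwise, form a cycle of sign $-1$;

\noindent(K2) the cycle about each interior edge has sign $-1$.

\smallskip
A {\it reflection} reverses all arrows at one side and preserves these conditions. For the sides $1,2,3,4$ of a tetrahedron, (K1) implies
\begin{equation}\label{pfaff}
\ep_{12}\ep_{34}=\ep_{13}\ep_{42}=\ep_{14}\ep_{23}.
\end{equation}

Introduce an odd variable $\theta_f$ for each side. The {\it contraction} $\langle\cdot\rangle$ eliminates the variables of glued sides $f,f'$. It sends $1$ to $1$, the product $\theta_f\theta_{f'}$ to $\ep_{ff'}$, and each of $\theta_f,\theta_{f'}$ to zero.

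Let $S_0,S_1$ be the Neveu--Schwarz and Ramond double sine functions of Appendix I, with indices read modulo two. The {\it weight} of a positive tetrahedron is
\begin{equation}\label{weight}
W=w_0\,(1+\ep_{12}\ep_{34}\,\theta_1\theta_2\theta_3\theta_4)+\sum_{f<g}\ep_{fg}\,w_{q(f,g)}\,\theta_f\theta_g,
\end{equation}
where $q(f,g)$ is the quad containing the common edge of $f$ and $g$, and
$$w_0=S_0(z_q)S_0(z_{q'})S_0(z_{q''}),\qquad w_q=S_0(z_q)S_1(z_{q'})S_1(z_{q''}).$$

We give each edge variable the measure $dx_e/2$ and the gauge group the measure $\prod du_i$. If all faces are glued, the {\it state integral} is
$$Z(\T,\alpha,\ep)=\int_{\text{states}/\text{gauge}}\Big\langle\prod_\Delta W_\Delta\Big\rangle .$$
If $\T$ triangulates a polyhedron with boundary triangulation $\Sigma$, we integrate only over the interior edges and call the result $\psi_\T$. Let $\mathcal S(\Sigma)$ denote the space of Schwartz functions of states on $\Sigma$ modulo gauge, with values in the Grassmann algebra on the triangles of $\Sigma$.

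\begin{Lem}\label{conv}
For positive angles, $Z(\T,\alpha,\ep)$ converges absolutely, is real, and is invariant under reflections. Likewise $\psi_\T\in\mathcal S(\Sigma)$, and it depends continuously on the angles.
\end{Lem}

\pf By \eqref{infty}, each component of $W$ is bounded by a constant times
$$\exp\Big(-\frac Q2\sum_q\big(\frac\pi2-\alpha_q\big)|y_q|\Big).$$
If $|y_3|$ is largest, then $|y_3|=|y_1|+|y_2|$, and the sum equals $\alpha_2|y_1|+\alpha_1|y_2|$. Thus $W$ decays exponentially in the shears, locally uniformly in the angles. By Cauchy's estimates so do its derivatives. The shears are injective on states modulo gauge by (b), which gives the assertions on convergence and continuity. The substitution $x\mapsto-x$ conjugates the integrand, and a reflection is the substitution $\theta_f\mapsto-\theta_f$.\eop

\section{Basic calculation and the pentagon}

Let $a_i,d_i$, for $i=1,2,3$, have positive real parts and satisfy $\sum(a_i+d_i)=Q$. For $n,l\in\{0,1\}^3$, set
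$$[n;l]=\int_\R\prod_iS_{n_i}(a_i+ix)S_{l_i}(d_i-ix)\,dx,\qquad\Pi(n;l)=\prod_{i,j}S_{n_i+l_j}(a_i+d_j).$$
A bar interchanges the digits $0$ and $1$. The following is a form of the star-triangle relation of \cite{HPS}.

\begin{Prop}\label{basic}
We have $[n;l]\pm[\bar n;\bar l]=2\,\Pi(n;l)$ in the following cases. The plus sign holds if $n=l=000$, or if each of $n,l$ has exactly one digit $1$. The minus sign holds if one of $n,l$ is $000$ and the other has exactly two digits $1$.
\end{Prop}

\pf For $n\in\Z$, let $\Gamma(z,n)=S_n(z)$, except that the sign is reversed when $n\equiv3\pmod4$. Thus $\Gamma(z,n+2)=(-1)^n\Gamma(z,n)$. Bold letters denote elements of $\C\times\Z$. Put $\beta_\pm=(b^{\pm1},\pm1)$ and $\vartheta_\pm(z,n)=\pi(b^{\pm1}z\pm n)/2$. Then \eqref{shift} becomes
$$\Gamma({\bf z}+\beta_\pm)=\pm2\sin\vartheta_\pm({\bf z})\,\Gamma({\bf z}).$$
Let ${\bf a}_i=(a_i,n_i)$ and ${\bf d}_i=(d_i,l_i)$ have total sum $(Q,0)$, and write ${\bf x}=(ix,k)$. We claim that
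\begin{equation}\label{star}
\sum_{k=0}^1(-1)^k\int_\R\prod_i\Gamma({\bf a}_i+{\bf x})\Gamma({\bf d}_i-{\bf x})\,dx=2(-1)^{n_1+n_2+n_3}\prod_{i,j}\Gamma({\bf a}_i+{\bf d}_j).
\end{equation}
The summand has period two in $k$. Let $\mathcal R$ be the left side divided by the product on the right. It is holomorphic in the parameters.

Take instead parameters with positive real parts and total sum $\beta_\mp$, and let $F$ be the corresponding product of six functions $\Gamma$. Write $A_i,D_i,X$ for the values of $\vartheta_\pm$ on ${\bf a}_i,{\bf d}_i,{\bf x}$, so that $\sum(A_i+D_i)=0$. Apply the shift ${\bf x}\mapsto{\bf x}+\beta_\pm$ to $\prod\Gamma({\bf a}_i+{\bf x})\Gamma({\bf d}_i+\beta_\pm-{\bf x})$. The shift crosses no pole, is permitted by \eqref{infty}, and reverses $(-1)^k$. Therefore
$$\sum_k(-1)^k\int F\,P\,dx=0,\qquad P=\prod_i\sin(A_i+X)+\prod_i\sin(D_i-X).$$
The terms $e^{\pm3iX}$ cancel in $P$. Evaluating at $X=-A_1$ and $X=-A_2$ then gives
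$$P\sin(A_1-A_2)=\sin(A_1+X)\prod_j\sin(A_2+D_j)-\sin(A_2+X)\prod_j\sin(A_1+D_j).$$
It follows that $\mathcal R$ takes the same value whether $\beta_\pm$ is added to ${\bf a}_1$ or to ${\bf a}_2$.

Suppose that $b^2$ is irrational. Fix ${\bf a}_1+{\bf a}_2$ with $\re(a_1+a_2)>\max(b,b^{-1})$, and fix the other parameters. As a function of ${\bf a}_1$, the ratio $\mathcal R$ is defined on a strip wider than both shifts. It therefore extends to an entire function invariant under $\beta_+$ and $\beta_-$. These generate a dense subgroup of $\R\times\Z/4$, so the function is constant.

By analyticity and symmetry, $\mathcal R$ depends only on $\sum{\bf a}_i$. Translating $x$ and $k$ shows that $\mathcal R=(-1)^{n_1+n_2+n_3}\mathcal R_0$ for a constant $\mathcal R_0$. Now take all integers to be zero and let $a_1,d_1\to0$. Since $S_0(z)\sim1/\pi z$ and $S_1$ is regular at zero, the left side of \eqref{star} is asymptotic to
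$$\frac2{\pi(a_1+d_1)}\prod_{i=2,3}S_0(a_i)S_0(d_i).$$
By the reflection formula in \eqref{shift}, the product on the right is asymptotic to half of this. Thus $\mathcal R_0=2$, and \eqref{star} follows for all $b$ by continuity.

Finally, take $(n;l)$ in \eqref{star} to be $(0,0,0;0,0,0)$, $(1,0,0;-1,0,0)$ and $(1,-1,0;0,0,0)$. The remaining cases follow by permuting the $a_i$, permuting the $d_i$, and interchanging the two sets.\eop

Consider a bipyramid triangulated either by three tetrahedra about a central edge $e$ or by two tetrahedra. We call angles and Kasteleyn orientations on the two triangulations {\it compatible} if the total angles and the path signs agree about each of the nine outer edges.

\begin{Thm}\label{pent}
Suppose that the three tetrahedra are positive, Kasteleyn oriented, and have total angle $2\pi$ about $e$. Then the two tetrahedra admit compatible positive angles and a compatible Kasteleyn orientation. For any such data,
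$$\frac12\int\langle W_1W_2W_3\rangle\,dx_e=\langle W_+W_-\rangle .$$
In particular, the state integral is invariant under this 3--2 move.
\end{Thm}

\pf Up to the sign of $x=x_e$, the arguments of the $i$th tetrahedron are
$$a_i+ix,\qquad d_i-ix,\qquad Q-a_i-d_i,$$
the last of which lies on $e$. By (a) and the angle condition, $\sum(a_i+d_i)=Q$. By (a) again, the arguments of the two tetrahedra are $a_{i+1}+d_i$ and $a_i+d_{i+1}$. By the reflection formula, the equality of any one coefficient is thus an instance of Proposition \ref{basic}, provided that the signs agree. The signs are checked in Appendix II.\eop

\section{Quantum Ptolemy transformations}\label{sec:flip}

We first record a criterion for convergence. Call a family of functions on $\R^n$ {\it tame} if there are $\delta,C>0$ with the following property. Each member is $e^h$, where $h$ is holomorphic with $|h(z)|\leq C(1+|z|^2)$ for $|\im z|<\delta$, and $\re h\leq C$ on $\R^n$.

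By Cauchy's estimates, the derivatives of any given order of a tame family are bounded by a fixed polynomial. If such a family converges pointwise, then its multiplication operators on Schwartz space are therefore equicontinuous and converge strongly. If it is also bounded by $Ce^{-c|z|}$ on $\R^n$, then it converges in Schwartz space.

After reflections, the sides $T,B,I,O$ of a tetrahedron can be put in the {\it normal form}
\begin{equation}\label{normal}
\ep_{TB}=\ep_{TI}=\ep_{TO}=\ep_{BO}=1,\qquad\ep_{BI}=\ep_{IO}=-1.
\end{equation}
Using the same letters for the odd variables, and numbering the quads accordingly, we have
$$W=w_0(1-TBIO)+w_1(TI+BO)+w_2(TO-BI)+w_3(TB-IO).$$

Let $e$ be an edge of a triangulated surface with oriented dual fatgraph, and suppose that the arrow across $e$ points from the triangle $I'$ to the triangle $O'$. To flip $e$, attach a tetrahedron with $\ep_{I'I}=\ep_{O'O}=1$. Then (K2) holds about $e$. The sides $T,B$ meet along the new edge $e'$, and path signs orient the new fatgraph. Define
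$$U(\alpha)\psi=\frac12\int\langle W\psi\rangle\,dx_e .$$
On the odd variables, $U(\alpha)$ acts by
\begin{equation}\label{matrix}
\begin{aligned}
1&\mapsto w_0+w_3TB,&\qquad I'O'&\mapsto w_3+w_0TB,\\
I'&\mapsto-w_1T+w_2B,&O'&\mapsto-w_2T-w_1B.
\end{aligned}
\end{equation}
Both blocks are diagonalized by constant unitary matrices, with eigenvalues $w_0\pm w_3$ and $-(w_1\pm iw_2)$.

Write $y_1=\xi+v$, $y_2=\xi-v$ and $y_3=-2\xi$. Then $\xi$ does not involve $x_e$ or $x_{e'}$, while $v$ involves them only through $\pm(x_e+x_{e'})$. Up to a linear substitution, $U(\alpha)$ is therefore a convolution in $x_e$. Its Fourier multipliers are the transforms $\widehat w(p,\xi)=\frac12\int e^{i\pi pv}w\,dv$ of the four eigenvalues.

\begin{Prop}\label{fourier}
Put $c_\pm=z_3/2\pm ip$, $\;\eta=e^{i\pi/4}$ and $E=e^{Q(\alpha_2-\alpha_1)p/2}$. Then
\begin{align*}
\widehat w_0+\widehat w_3&=E\,S_0(c_+)S_0(c_-),&\widehat w_1+i\widehat w_2&=\eta\,E\,S_0(c_+)S_1(c_-),\\
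\widehat w_0-\widehat w_3&=E\,S_1(c_+)S_1(c_-),&\widehat w_1-i\widehat w_2&=\eta^{-1}E\,S_1(c_+)S_0(c_-).
\end{align*}
\end{Prop}

\pf A shift of the contour produces the factor $E$ and reduces us to $\alpha_1=\alpha_2$. In Proposition \ref{basic}, take $x=v$ and
$$a_1=d_1=\frac{Q-z_3}2,\qquad a_2,d_2=\frac{c_+}2\pm iR,\qquad a_3,d_3=\frac{c_-}2\mp iR,$$
and let $R\to\infty$. By \eqref{infty},
$$S_n(c/2+w)S_l(c/2-w)\sim\eta^{n-l}e^{-i\pi(c-Q)w/2}\qquad\text{as }\im w\to+\infty.$$
Divide both sides by $e^{\pi(z_3-2Q)R/2}$. The second and third pairs in the integrand then stay bounded and tend to $e^{i\pi pv}\eta^{n_2-l_2+l_3-n_3}$, so dominated convergence applies. On the right, the six factors with $i\neq j$ tend to a power of $\eta$.

For $(n;l)=(000;000)$ all phases are trivial. For $(010;001)$ the two integrals acquire the phases $i,-i$, and the right side acquires $i$. For $(010;100)$ the phases are $\eta,\eta^{-1}$ and $1$. Multiplying by $S_{n_1+l_1}(z_3)=1/S_{n_1+l_1}(a_1+d_1)$ gives three of the formulas. The fourth follows from $v\mapsto-v$.\eop

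\begin{Thm}\label{flip}
As $\alpha\to(0,0,\pi)$, the operators $U(\alpha)$ are equicontinuous on Schwartz space and converge strongly to an operator $U$, which extends unitarily to $L^2$. The operators $U$ satisfy the involution, commutation and pentagon relations, the two sides of a relation being oriented so that their path signs agree. The convergence and the relations also hold on the spaces $\mathcal S(\Sigma)$.
\end{Thm}

\pf By \eqref{infty}, the product of the two functions $S_n$ in a multiplier is bounded by a constant times $e^{-Q(\alpha_1+\alpha_2)|p|/2}$. Hence the multipliers form a tame family near the flat angles, and they converge. In the limit, $E=1$ and $\re c_\pm=Q/2$, so they have modulus one and $U$ is unitary. For $\mathcal S(\Sigma)$, we fix the gauge on edges other than $e$ and argue in the same way.

The flip from $e'$ back to $e$ attaches the mirror image of the first tetrahedron. This negates the shears, which conjugates the $w$'s, and it reverses the six arrows in \eqref{normal}. By (K2) about $e'$, both arrows between the two tetrahedra may be taken to point into the second. The paths from $I'$ and $O'$ to their new copies then have sign $+1$, and contraction gives the adjoints of the two matrices in \eqref{matrix}. Thus the second flip is $U^*=U^{-1}$.

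Flips in different quadrilaterals commute by Fubini's theorem. In the pentagon relation, the three flips form a bipyramid whose central edge has angles $\pi,0,\pi$. Perturb these to $\pi-\delta,2\delta,\pi-\delta$, making all three tetrahedra positive. Apply Theorem \ref{pent} and let $\delta\to0$.\eop

\section{Spin structures and the convex hull construction}

Fix a spin structure, with lift $\rho$ acting on $V=\C^2$. Each cusp $i$ of the universal cover determines a line $L_i\subset V$. Choose $v_i\in L_i$ so that $\rho(\gamma)v_i=\pm v_{\gamma i}$, and put $\lambda_{ij}=\det(v_i,v_j)$. For an ideal simplex $\delta$ of positive dimension, define $K_\delta$ by the exact sequence
\begin{equation}\label{exact}
0\to K_\delta\to\bigoplus_{i\in\delta}L_i\to V\to0,
\end{equation}
in which the third map is the sum.

For an oriented triangle $f=(ijk)$, the line $K_f$ carries the quadratic form
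$$\det(u_i,u_j)=\det(u_j,u_k)=\det(u_k,u_i),$$
which changes sign with the orientation. For each oriented triangle with vertices in a cell, choose a vector $u^f\in K_f$ on which this form is $1$. It is unique up to sign.

Move $i$ to infinity with $v_i=(1,0)$, and let $p_j,p_k\in\C$ be the other two vertices. Writing $u^f_i$ for the coefficient of $v_i$, we find that $(u^f_i)^2=p_k-p_j$. Thus the three sides of a tetrahedron at $i$ give square roots of the edge vectors of its cusp triangle, traversed cyclically.

Suppose that the side $g$ follows $f$ counterclockwise at $i$ and meets it at the angle $\alpha\in[0,\pi]$. Let $f'$ be the side glued to $f$. We may then define signs by
\begin{equation}\label{signs}
u^g_i/u^f_i\in\ep_{fg}\,e^{i(\pi-\alpha)/2}\,\R_+,\qquad u^{f'}=-i\,\ep_{ff'}\,u^f .
\end{equation}
At the other end $j$ of the common edge, the order of $f$ and $g$ is reversed and $u^f_j/u^g_j=-u^g_i/u^f_i$. Hence $\ep_{gf}=-\ep_{fg}$ consistently. Clearly also $\ep_{f'f}=-\ep_{ff'}$.

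\begin{Lem}\label{spin}
This orientation is Kasteleyn, and changing the sign of $u^f$ is a reflection. Two fans about an edge with the same first side, last side and total angle have the same path sign.
\end{Lem}

\pf The product of $e^{i(\pi-\alpha_q)/2}$ over a tetrahedron is $-1$, which gives (K1). For a fan from $f$ to $g$ with total angle $\Theta$, multiplying the relations \eqref{signs} shows that $u^g_i/u^f_i$ is a positive multiple of the path sign times $e^{i(\pi-\Theta)/2}$. This gives the last assertion, and with $\Theta=2\pi$ it gives (K2).\eop

Let $P$ be a cell, and let $\Sigma$ be a triangulation of its boundary subdividing its faces. Choose a regular triangulation $\T$ of $P$, with its hyperbolic angles. Apply to $\psi_\T$ the operators $U$ for a sequence of flips within faces leading to $\Sigma$. Call the result $\psi_{P,\Sigma}\in\mathcal S(\Sigma)$.

We use the following observation. Suppose that two polyhedra are glued along a triangulated face, and that the same flip $U$ is applied from each side. Then the glued integral is unchanged. Indeed, for positive angles Fubini's theorem allows both tetrahedra to be attached to the same side. In the flat limit they then cancel by Theorem \ref{flip}. The same applies when both faces belong to one polyhedron.

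\begin{Prop}\label{cell}
The function $\psi_{P,\Sigma}$ is independent of $\T$ and of the sequence of flips.
\end{Prop}

\pf Two sequences of flips between the same triangulations of a polygon differ by the relations in Theorem \ref{flip}. The signs are compatible by Lemma \ref{spin}, here and below.

By Theorem D(iii), it remains to consider a bistellar flip of $\T$. The vertices of $P$ lie on a sphere, so the flip is supported on five points in general position or on four coplanar points. The first case is Theorem \ref{pent}.

In the second case, consider a pyramid over the planar quadrilateral. Its two tetrahedra, together with a flat one attached to the base, surround a diagonal with total angle $2\pi$. Perturb the angles so that all three are positive and this total is preserved. Applying Theorem \ref{pent} and passing to the limit shows that $U$ carries the weight of one triangulation of the pyramid to that of the other.

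If the quadrilateral lies on the boundary of $P$, this is the required identity. If it lies in the interior, then the bistellar flip takes place in two pyramids with a common base, and the observation above applies.\eop

\begin{Thm}\label{inv}
Let $\T$ be subordinate to the canonical decomposition. As positive angles $\alpha$ tend to the hyperbolic ones, $Z(\T,\alpha,\ep)$ tends to a limit $Z_b(M,\sigma)$. This limit depends only on the oriented spin manifold $(M,\sigma)$.
\end{Thm}

\pf On each face, choose one of the triangulations in the inserted sequence. This assigns each flat tetrahedron to an adjacent cell and determines a triangulation $\Sigma_P$ of each $\partial P$. By the argument for (b), a state which is a gauge transformation on every $\Sigma_P$ is one globally. Hence
\begin{equation}\label{pair}
(\psi_P)_P\longmapsto\int_{\text{states}/\text{gauge}}\Big\langle\prod_P\psi_P\Big\rangle
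\end{equation}
is a continuous multilinear form on the spaces $\mathcal S(\Sigma_P)$.

By Fubini's theorem, $Z(\T,\alpha,\ep)$ is its value on functions built from the positive weights and the operators $U(\alpha)$. These functions converge to $\psi_{P,\Sigma_P}$ by Lemma \ref{conv} and Theorem \ref{flip}. The limit is independent of all choices by Proposition \ref{cell} and the observation preceding it. Finally, the canonical decomposition is a topological invariant by Mostow--Prasad rigidity.\eop

\section{Odd Ptolemy equations and torsion}

In this section, $\T$ is at first any ideal triangulation of $M$, with $N$ tetrahedra. Let $\rho$ be any representation in $SL(2,\C)$ with vectors $v_i$ as above, such that $\lambda_e\neq0$ on every edge. Twist $\rho$ by $t^\varphi$ for some $\varphi\in H^1(M;\Z)$, and assume that $\varphi\neq0$ or that $\rho$ is irreducible. We work over $\C(t)$.

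For $f=(ijk)$, the line $K_f$ is spanned by
$$r_f=\lambda_{jk}v_i\oplus\lambda_{ki}v_j\oplus\lambda_{ij}v_k.$$
The inclusions $K_f\subset K_\Delta$ define a coboundary map $d:\bigoplus_fK_f\to\bigoplus_\Delta K_\Delta$ between spaces of dimension $2N$. In a tetrahedron $0123$, the coefficient of $v_3$ in $d(\sum\theta_fr_f)$ is
$$\lambda_{12}\theta_0-\lambda_{02}\theta_1+\lambda_{01}\theta_2,$$
where $\theta_i$ belongs to the face opposite $i$. This and its three analogues are the odd Ptolemy equations of \cite{GY}.

Choose two of these equations in each tetrahedron, belonging to vertices $i$ and $j$, and let $e_\Delta$ be the edge opposite $ij$. Let $F(t)$ be the resulting square matrix, with powers of $t$ recording the chosen lifts of the faces. The precise form of Theorem C is

\begin{Thm}\label{GYthm}
With the convention that the torsion of a non-acyclic complex is zero,
$$\frac{\det F(t)}{\prod_e\lambda_e\prod_\Delta\lambda_{e_\Delta}}=\pm t^n\,\tau(M,\rho\otimes t^\varphi).$$
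\end{Thm}

\pf Summing \eqref{exact} over the simplices of $\T$ of dimensions $1,2,3$ gives an exact sequence of cochain complexes
$$0\to\mathcal K\to\mathcal L\to\mathcal V\to0.$$
Here $\mathcal K$ is just the map $d$. The complex $\mathcal V$ is the twisted chain complex of the spine dual to $\T$, and so it computes the torsion of $M$. A pair $(\delta,i)$ with $i\in\delta$ is a simplex in the link of $i$. Thus $\mathcal L$ is the cochain complex of the cusp tori with coefficients in the rank one local system $L_i\otimes t^\varphi$.

Suppose that this local system is non-trivial on every cusp. Then $\mathcal L$ is acyclic with torsion $\pm t^n$, as one sees from the cell structure of the torus with one vertex. So $\mathcal V$ is acyclic exactly when $d$ is invertible.

Give $K_\delta$ the volume form induced through \eqref{exact} by the $v_i$ and $\det$. The vector $r_f$ has volume $\pm1$. The coefficients of $v_i,v_j$ are coordinates on $K_\Delta$ with determinant $\pm\lambda_{e_\Delta}$. For an edge, \eqref{exact} is an isomorphism of determinant $\pm\lambda_e$. Multiplicativity of torsion \cite{Tur} now gives
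\begin{equation}\label{dtor}
\det d=\frac{\pm\det F(t)}{\prod_\Delta\lambda_{e_\Delta}}=\pm t^n\,\tau(M,\rho\otimes t^\varphi)\prod_e\lambda_e .
\end{equation}

If the local system is trivial on some cusp, then $H^3(\mathcal L)\neq0$. Our hypothesis gives $H^3(\mathcal V)=H_0(M;V\otimes t^\varphi)=0$, so $d$ is not onto. The boundary then has non-zero twisted homology, so by duality $M$ does too, and both sides vanish.\eop

We return to a subordinate triangulation and the lifted holonomy. A {\it shape} is a triple of non-zero numbers $\ell_q$ with sum zero which form a positively oriented, possibly degenerate, Euclidean triangle. Let $m_q=|\ell_q|$, and let $m$ be the semiperimeter, $A$ the area, and $\alpha_q$ the angle opposite $\ell_q$. The {\it hyperbolic shape} of a tetrahedron is $\ell_q=\pm\prod_{e\in q}\lambda_e$, with the signs of the Ptolemy relation. It is similar to each cusp triangle.

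To a shape we associate the skew matrix
$$J_{fg}=\ep_{fg}\sqrt{1-m_q/m},\qquad q=q(f,g).$$
For positive shapes, the square root equals $\sqrt{\tan(\alpha_{q'}/2)\tan(\alpha_{q''}/2)}$. By \eqref{pfaff}, we have $J^2=-1$ and $\operatorname{Pf}J=\ep_{12}\ep_{34}$. Define
$$\mathcal P=\Big\langle\prod_\Delta\exp\Big(\sum_{f<g}J_{fg}\theta_f\theta_g\Big)\Big\rangle,$$
which is a continuous function of the shapes.

\begin{Prop}\label{Pf}
At the hyperbolic shapes, $\;\mathcal P=|\todd(M,\sigma)|\,\prod_e|\lambda_e|\,\prod_\Delta m_\Delta^{-1/2}$.
\end{Prop}

\pf Regard $J$ as a block matrix on $\C^{4N}$. Let $J'$ be the matrix with entries $\ep_{ff'}$ for glued sides, so that $J'^2=-1$. Wick's formula gives $\mathcal P^2=\det(1-JJ')=\det(J+J')$. If $J$ is scaled by a factor in $[0,1)$, then the first determinant does not vanish. Hence $\mathcal P\geq0$ by continuity.

Embed $K_\Delta^*$ in $\C^4$ by evaluating on the four vectors $u^f$. We claim that its image is the $i$-eigenspace of $J$. The image is spanned by the vectors $u=(u^f_j)_f$, one for each vertex $j$. Scale $u$ so that its three non-zero entries have squared moduli $m_q$. Then $\sum(u^f_j)^2=0$ and $\sum|u^f_j|^2=2m$. By \eqref{signs} and the half-angle formula,
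$$\im(\bar u^f_ju^g_j)=mJ_{fg}$$
for the three sides at $j$. These identities give $Ju=iu$ in those three entries. By \eqref{pfaff}, the fourth entry of $Ju$ is a multiple of $\det(\re u,\im u,u)=0$. This proves the claim.

For $u\in\bigoplus K_\Delta^*$, the second equation in \eqref{signs} shows that the entries of $(J+J')u$ at $f$ and $f'$ both have modulus $|(d^*u)(u^f)|$. Moreover, $J+J'$ maps the $\pm i$-eigenspace of $J$ to that of $J'$. Therefore $\mathcal P=2^N|\det d|$, where this determinant is computed in the bases $u^f$ and in orthonormal bases of the $K_\Delta$, for the metrics dual to those induced from $\C^4$.

It remains to compare these bases with those in \eqref{dtor}. Up to a phase, $u^f=r_f/\sqrt{\lambda_{ij}\lambda_{jk}\lambda_{ki}}$. The product over all faces of $|\lambda_{ij}\lambda_{jk}\lambda_{ki}|$ is $\prod_\Delta m_1m_2m_3$. Let $\nu$ be the norm of the volume element of $K_\Delta$. The bivector $r_f\wedge r_g$ is the volume element times $\pm\lambda$ of the common edge, so
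$$\|u^f\wedge u^g\|^2=\nu^2\,\frac{m_{q(f,g)}}{m_1m_2m_3}.$$
These six numbers sum to $1$ by the Cauchy--Binet formula, whence $\nu^2=m_1m_2m_3/4m$. The change of bases thus multiplies $|\det d|$ by $\prod_\Delta(4m)^{-1/2}$, and \eqref{dtor} finishes the proof.\eop

\section{The classical limit}

Let $\Lambda$ be the Lobachevsky function, continued holomorphically to $0<\re\zeta<\pi$. A tetrahedron has volume $\Vol_\Delta=\sum\Lambda(\alpha_q)$. For any shape, define the {\it normalized weight}
$$\widetilde W=\exp\Big(\frac{\Vol_\Delta}{2\pi b^2}-\frac i{2b}\sum_qy_q\log m_q\Big)\,W.$$
Write $\widetilde U$ for the corresponding operator of a flip.

At the hyperbolic shapes, the plane waves cancel in the product over $\T$. Indeed, the coefficient of $x_e$ in $\sum y_q\log m_q$ is, up to sign, the sum about $e$ of the shears of the state $\log|\lambda|$. This vanishes by (a). The normalized weights therefore compute $e^{\Vol(M)/2\pi b^2}Z_b(M,\sigma)$.

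\begin{Prop}\label{pos}
For a positive shape, $\widetilde W$ converges as $b\to0$, in the Schwartz space of the shears, to
$$G=C\,e^{-\pi H/4}\exp\Big(\sum_{f<g}J_{fg}\theta_f\theta_g\Big),$$
where
$$H=\sum_q\cot\alpha_q\,y_q^2=\frac1{2A}\Big|\sum_qx_q\ell_q\Big|^2,\qquad C=\sqrt{\frac m{2A}}\;\prod_qm_q^{\alpha_q/2\pi}.$$
\end{Prop}

\pf Apply \eqref{semi} with $\zeta=(1+b^2)\alpha_q+i\pi by_q$. Expand $\Lambda$ to second order, using $\Lambda'=-\log(2\sin)$ and $\Lambda''=-\cot$. The terms of orders $b^{-2}$ and $b^{-1}$ cancel against the normalization. The limit of $\widetilde w_0$ is
$$e^{-\pi H/4}\prod_q(2\sin\alpha_q)^{\alpha_q/2\pi}\big(2\sin(\alpha_q/2)\big)^{-1/2},$$
and $S_1(z_q)/S_0(z_q)\to\sqrt{\tan(\alpha_q/2)}$. This is $G$ by elementary trigonometry.

Since $\cot$ is bounded on closed substrips, the logarithms of the components are $O(1+|y|^2)$ on a fixed tube. It therefore suffices to prove a uniform bound $C'e^{-c|y|}$ for real $y$.

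Consider $\phi(y)=\sum\re\Lambda(\alpha_q+iy_q)$ on the plane $\sum y_q=0$. The derivative of its $q$th term is $\arg\sin(\alpha_q+iy_q)$. Hence $\phi=\sum(\pi/2-\alpha_q)|y_q|+O(1)$, which grows linearly as in Lemma \ref{conv}.

At a critical point, the three numbers $\sin(\alpha_q+iy_q)$ have the same argument. The law of cosines, valid for complex angles with sum $\pi$, then shows that each $\cos(\alpha_q+iy_q)$ is real. This forces $y=0$. The Hessian there is the positive definite form $H$, so
$$\phi(y)-\phi(0)\geq c\min(|y|^2,|y|).$$
By \eqref{semi}, the logarithm of the modulus of each component of $\widetilde W$ is at most
$$-\frac{\phi(\pi by)-\phi(0)}{2\pi b^2}+O(1+b|y|).$$
This gives the required bound for small $b$.\eop

\begin{Prop}\label{flat}
For a flat shape, $\widetilde U$ converges as $b\to0$ to an operator $U_0$. As positive shapes tend to the flat one, the operators with kernel $G$ converge to the same $U_0$. Both convergences are strong and equicontinuous on Schwartz space and on $\mathcal S(\Sigma)$.
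\end{Prop}

\pf Consider all shapes near the flat one, including the flat one itself. The normalization multiplies each multiplier of Proposition \ref{fourier} by
$$\exp\Big(\frac{\Vol_\Delta}{2\pi b^2}-\frac{i\xi}{2b}\log\frac{m_1m_2}{m_3^2}\Big)$$
and replaces $p$ by $p-\log(m_1/m_2)/2\pi b$. The real part of $\pi bc_\pm$ is near $\pi/2$, so \eqref{semi} applies uniformly. It shows that the logarithm of a normalized multiplier has the form
$$b^{-2}h(bp,b\xi)+k(bp,b\xi)+O\big(b(1+|p|+|\xi|)\big).$$
Here $h$ and $k$ are holomorphic on a fixed tube and depend continuously on the shape. The second derivatives of $h$ and the first derivatives of $k$ are bounded.

For a positive shape, Proposition \ref{pos} shows that the multiplier converges to the Fourier transform of a Gaussian times an eigenvalue of \eqref{matrix}, formed from $J$. This limit is non-zero. Hence $h$ and its gradient vanish at the origin, and by continuity they also vanish there for the flat shape.

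It follows that for every shape in question the multiplier converges to $\exp(h_2(p,\xi)+k(0))$, where $h_2$ is the quadratic part of $h$. For the flat shape the multipliers have modulus one, so they form a tame family in $b$. The limits depend continuously on the shape and satisfy $\re h_2\leq0$, so they form a tame family in the shape. Both assertions follow.\eop

We can now complete the proof of Theorem A by computing $U_0$ from $G$. As a function of $x_3=x_e+x_{e'}$, the Gaussian $Ce^{-\pi H/4}$ has mass tending to $1$ for the measure $dx_e/2$. It concentrates on
$$(m_1+m_2)(x_e+x_{e'})=m_1x_1+m_2x_2,$$
which is the differential of the Ptolemy relation in logarithmic coordinates. Since $m=m_3=m_1+m_2$ in the limit, \eqref{matrix} becomes the Grassmann substitution given by the rotation with entries $\sqrt{m_1/m_3}$ and $\sqrt{m_2/m_3}$. This is the odd Ptolemy transformation, with signs fixed by the orientation.

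\medskip
To evaluate the remaining Gaussian integral, choose a set $E_0$ of $s$ edges whose incidence matrix $\mathsf I$ with the cusps is invertible. The quotient measure is then $2^{-s}|\det\mathsf I|\prod_{e\notin E_0}dx_e/2$ on the slice where $x$ vanishes on $E_0$.

For any shapes, let $D$ be the $N\times N$ matrix with entries $\sum_qw_q\ell_q$. Its columns are the tetrahedra, and $w\in Y$ runs over the edges outside $E_0$ and the meridians. After its columns are rescaled, $D$ is the Jacobian of the corresponding gluing equations. At the hyperbolic shapes, we put
\begin{equation}\label{tev}
\tev(M)=\pm\frac{\det D}{\det\mathsf I\,\prod_e\lambda_e^2}.
\end{equation}
For one cusp we have $\det\mathsf I=2$, and \eqref{tev} is the formula of \cite{DG} with the flattening monomial written in $\lambda$-lengths. For several cusps, \eqref{tev} fixes our normalization.

\begin{Lem}\label{nondeg}
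The matrix $D$ is invertible at the hyperbolic shapes.
\end{Lem}

\pf Let $w$ be a complex combination of the $N$ vectors indexing the rows, with $\sum_qw_q\ell_q=0$ in each tetrahedron. Then $w_{q'}-w_{q''}=c_\Delta\ell_q$ for some numbers $c_\Delta$. By Theorem D(i), $\Omega(w,\bar w)=0$. This expression is a non-zero multiple of $\sum|c_\Delta|^2A_\Delta$, so $c_\Delta=0$ in every positive tetrahedron.

By Theorem D(i) again, the shears of $w$ sum to zero about each edge. Take the flat tetrahedra in a face in order, starting from one side. The diagonal covered by one of them meets it once, and otherwise meets only positive tetrahedra and earlier flat ones. Since $\ell_q\neq0$, induction gives $c_\Delta=0$ throughout, and so $w=0$. The $N$ vectors are independent in $Y$, which proves the lemma.\eop

Near the hyperbolic shapes, define a matrix $\kappa$ by requiring that the row of $\mathfrak l_j$ equal $\sum_i\kappa_{ij}$ times the row of $\mathfrak m_i$, modulo the rows of edges. It is continuous by Lemma \ref{nondeg}. At the hyperbolic shapes it is $\operatorname{diag}(\kappa_j)$ by Theorem D(i).

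\begin{Lem}\label{hess}
For positive shapes, the form $\sum_\Delta H_\Delta$ on the slice has determinant
$$\det H=|\det D|^2\,\frac{|\det\im\kappa|}{2^s\prod_\Delta2A_\Delta}.$$
\end{Lem}

\pf Identify $Y$ with $\C^N$ by $w\mapsto(\sum_qw_q\ell_q/\sqrt{2A_\Delta})_\Delta$. The standard Hermitian product then has real part $\sum H_\Delta$ and imaginary part $\pm\Omega$. The Gram matrix of the edges and meridians is therefore real. Its determinant is
$$\frac{|\det D|^2}{\prod2A_\Delta}=\det H\cdot\det\mathsf G,$$
where $\mathsf G$ is the Gram matrix of the meridians projected orthogonally to the complex span of the edges.

By Theorem D(i), this projection changes each peripheral vector by a real combination of edges. It thus preserves $\Omega$ on peripheral vectors. After projection, $\mathfrak l_j=\sum_i\kappa_{ij}\mathfrak m_i$. Pairing with the meridians gives $\mathsf G\cdot\im\kappa=\pm2$, and the formula follows.\eop

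\begin{Thm}
The limit in Theorem B holds.
\end{Thm}

\pf Write $e^{\Vol(M)/2\pi b^2}Z_b(M,\sigma)$ as the pairing \eqref{pair} of functions built from the weights $\widetilde W$ and the operators $\widetilde U$. By Propositions \ref{pos} and \ref{flat}, it converges as $b\to0$ to the same pairing built from $G$ and $U_0$.

By Proposition \ref{flat} again, this is the limit of the integral with weight $G$ on every tetrahedron, as positive shapes tend to the hyperbolic ones. That integral is Gaussian, and by Lemma \ref{hess} it equals
$$\frac{|\det\mathsf I|}{2^s}\cdot\frac{\mathcal P\prod_\Delta C_\Delta}{\sqrt{\det H}}=\frac{|\det\mathsf I|}{|\det D|}\cdot\frac{\mathcal P\,\prod_\Delta\sqrt{m_\Delta}\,\prod_{\Delta,q}m_q^{\alpha_q/2\pi}}{\sqrt{2^s|\det\im\kappa|}}.$$
The areas have cancelled, so the right side is continuous at the hyperbolic shapes. There the angles about each edge sum to $2\pi$, which gives $\prod m_q^{\alpha_q/2\pi}=\prod_e|\lambda_e|$. Substituting Proposition \ref{Pf} and \eqref{tev} completes the proof.\eop

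For example, the figure-eight knot has torsion polynomial $t-4+t^{-1}$, with $|\tev|=\sqrt3/2$ and $\im\kappa=2\sqrt3$. The limits for its two spin structures are $2\cdot3^{-3/4}$ and $6\cdot3^{-3/4}$. Thus $Z_b$ distinguishes them for all small $b$.

\appendix
\setcounter{equation}{0}
\renewcommand{\theequation}{I.\arabic{equation}}
\section*{Appendix I. Double sine functions}

For $0<\re z<Q$, the double sine function is defined by
$$\log S_b(z)=\int_0^\infty\Big(\frac{\sinh((Q/2-z)t)}{2\sinh(bt/2)\sinh(t/2b)}-\frac{Q-2z}t\Big)\frac{dt}t.$$
We use the following standard facts \cite{Rui}. The function $S_b$ is meromorphic, with no poles for $\re z>0$, and $S_b(z)\sim1/2\pi z$ at zero. It satisfies
$$S_b(z+b^{\pm1})=2\sin(\pi b^{\pm1}z)S_b(z),\qquad S_b(z)S_b(Q-z)=1.$$
Uniformly in vertical strips,
$$S_b(z)\sim\exp\Big(\mp\frac{i\pi}2\Big((z-Q/2)^2-\frac{b^2+b^{-2}}{12}\Big)\Big)\qquad\text{as }\im z\to\pm\infty.$$

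Define
$$S_0(z)=S_b\Big(\frac z2\Big)S_b\Big(\frac{z+Q}2\Big),\qquad S_1(z)=S_b\Big(\frac{z+b}2\Big)S_b\Big(\frac{z+b^{-1}}2\Big).$$
For $n=0,1$, these facts give
\begin{equation}\label{shift}
S_{n+1}(z+b^{\pm1})=2\sin\frac{\pi(b^{\pm1}z+n)}2\,S_n(z),\qquad S_n(z)S_n(Q-z)=1.
\end{equation}
With $\eta=e^{i\pi/4}$ and a real constant $C_b$, they also give
\begin{equation}\label{infty}
S_n(z)\sim\eta^{\pm n}\exp\Big(\mp\frac{i\pi}4\big((z-Q/2)^2+C_b\big)\Big)\qquad\text{as }\im z\to\pm\infty.
\end{equation}
Moreover, $|S_n|=1$ on the line $\re z=Q/2$, and $S_0(z)\sim1/\pi z$ at zero.

Finally, we claim that as $b\to0$, uniformly for $\delta\leq\re\zeta\leq\pi-\delta$,
\begin{equation}\label{semi}
\log S_n\Big(\frac\zeta{\pi b}\Big)=-\frac{\Lambda(\zeta)}{2\pi b^2}-\frac12\log\Big(2\sin\frac{\zeta+n\pi}2\Big)+O\big(b^2(1+|\zeta|)\big).
\end{equation}
To see this, put $z=b/2+\zeta/\pi b$ and $w=1/2-\zeta/\pi$ in the integral, and substitute $t=br$. Replacing $2\sinh(b^2r/2)$ by $b^2r$ gives
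$$\frac1{b^2}\int_0^\infty\Big(\frac{\sinh wr}{\sinh(r/2)}-2w\Big)\frac{dr}{r^2}=-\frac{\Lambda(\zeta)}{\pi b^2}.$$
Since $|1/x-1/(2\sinh(x/2))|\leq x/24$, the error is at most
$$\frac{b^2}{24}\int_0^\infty\frac{|\sinh wr|}{\sinh(r/2)}\,dr=O(b^2|w|).$$
Apply this to the two factors of $S_n$. Expanding $\Lambda$ to first order in the shifts of size $b^2$, and using $\Lambda(\zeta)=2\Lambda(\zeta/2)+2\Lambda(\zeta/2+\pi/2)$, gives \eqref{semi}.

\section*{Appendix II. Signs in the pentagon}

Here we complete the proof of Theorem \ref{pent}. Number the three tetrahedra counterclockwise as seen from the top of the bipyramid. The $i$th has outer sides $T_i$ on top and $B_i$ on the bottom, and inner sides $I_i,O_i$, where $O_i$ is glued to $I_{i+1}$.

By (K2), reflections allow us to arrange that $\ep_{O_iI_{i+1}}=1$, $\ep_{I_iO_i}=-1$ and $\ep_{T_iO_i}=\ep_{B_iO_i}=1$. Then (K1) forces the normal form \eqref{normal} in each tetrahedron. Let $X,X'$ be the inner sides of the upper and lower of the two tetrahedra. The compatible Kasteleyn orientation is
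$$\ep_{T_iX}=\ep_{XX'}=\ep_{X'B_i}=1,\qquad\ep_{T_iT_{i+1}}=-1,\qquad\ep_{B_iB_{i+1}}=1.$$
By \eqref{pfaff}, it is unique up to reflections at $X$ and $X'$.

Fix an even monomial in the outer variables. Let $\mathsf n(f)\in\{0,1\}$ record whether the variable of the side $f$ occurs in a term of the expansion. There are two complementary ways to occupy the inner sides of the three tetrahedra. Each contributes
$$\pm[n;l]\prod_iS_{n_i+l_i}(Q-a_i-d_i),\qquad n_i\equiv\mathsf n(T_i)+\mathsf n(I_i),\quad l_i\equiv\mathsf n(T_i)+\mathsf n(O_i).$$
Modulo two, we have
$$n_{i+1}+l_i\equiv\mathsf n(T_i)+\mathsf n(T_{i+1}),\qquad n_i+l_{i+1}\equiv\mathsf n(B_i)+\mathsf n(B_{i+1}).$$
Hence the corresponding coefficient of $\langle W_+W_-\rangle$ is $\pm\Pi(n;l)$ times the same product.

A path between two outer sides contributes its sign, and a closed loop contributes minus its sign. Up to cyclic rotation, the monomials of degree at most two give the following table, in which the common product is omitted.
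$$\begin{array}{c|c|c}
\text{monomial}&\text{three tetrahedra}&\text{two tetrahedra}\\\hline
1&\phantom{-}[000;000]+[111;111]&\phantom{-}\Pi(000;000)\\
T_1B_1&\phantom{-}[100;100]+[011;011]&\phantom{-}\Pi(100;100)\\
T_1T_2&-[100;010]-[011;101]&-\Pi(100;010)\\
B_1B_2&\phantom{-}[010;100]+[101;011]&\phantom{-}\Pi(010;100)\\
T_1B_2&\phantom{-}[110;000]-[001;111]&\phantom{-}\Pi(110;000)\\
B_1T_2&-[000;110]+[111;001]&-\Pi(000;110)
\end{array}$$
In each row, the middle entry is twice the last by Proposition \ref{basic}.

For degrees four and six, put $\gamma_f=\theta_f+i\,\partial/\partial\theta_f$. These operators anticommute, and $(\gamma_f\gamma_g)^2=1$. From \eqref{weight} and the definition of contraction,
$$\ep_{12}\ep_{34}\,\gamma_1\gamma_2\gamma_3\gamma_4W=W,\qquad\langle\gamma_f\gamma_{f'}F\rangle=\ep_{ff'}\langle F\rangle .$$
Multiply the first identity over the tetrahedra and apply the second. We find that $\langle W_1W_2W_3\rangle$ is fixed by $\prod_i\gamma_{T_i}\gamma_{B_i}$, and that $\langle W_+W_-\rangle$ is fixed by $-\gamma_{T_1}\gamma_{T_2}\gamma_{T_3}\gamma_{B_1}\gamma_{B_2}\gamma_{B_3}$. These are the same operator, and it interchanges degrees $k$ and $6-k$. The two sides therefore agree in all degrees.\eop

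\end{document}
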